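\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\bC}{\mathbf C}
\newcommand{\cO}{\mathcal O}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\eps}{\varepsilon}

\title{Angular momentum and flat tangent cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the conservation of angular momentum prevents tangent planes of arbitrary multiplicity from rotating, even when the excess is far from satisfying a Dini condition. For an area minimizing integral current, in any dimension and codimension, the flat tangent cone is unique as soon as the excess is $O(|\log r|^{-1/3})$. Every exponent larger than $1/3$ works for stationary integral varifolds. For general stationary varifolds every exponent larger than $1$ works, also when the plane is replaced by a regular cone. This last threshold is optimal, already for mass minimizing normal currents.
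\end{abstract}

\maketitle

\section{Introduction}

By the monotonicity formula, the rescalings of an area minimizing current around an interior point converge to cones along subsequences. Whether the limit depends on the subsequence is one of the basic open questions of the regularity theory. It does not for two-dimensional currents \cite{Whi}, nor when one of the limits has multiplicity one and a smooth link \cite{AA,Sim83}. With higher multiplicity the question is open in the simplest situation: all the limits might be planes, taken $Q$ times, which keep turning as the scale goes to zero.

These are the points for which Almgren introduced multiple valued functions \cite{Alm}. The link between such functions and currents, together with the Taylor expansions of the mass and of the first variation, is developed by De Lellis and Spadaro in \cite{DS2}. The works \cite{DSk,DMS,KW} prove that the tangent cone is unique at $\mathcal H^{m-2}$-almost every point of an $m$-dimensional area minimizing current. They also prove that the tangent plane is unique at the flat points where the current approaches it at a power rate. They give no information at a prescribed point where the convergence is slower.

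Let $E(r)$ be the scale invariant squared $L^2$ distance from the best plane in the ball of radius $r$. Comparing the planes at consecutive scales gives uniqueness when $E^p$ is integrable with respect to $dr/r$ for $p=1/2$. The monotonicity formula improves this to $p<1$. Both arguments show that the whole curve of rescalings has finite length. Neither reaches the rate $E(r)\sim|\log r|^{-1}$, which is the one a quartic obstruction produces at a regular cone (cf.~\cite{AS}).

In this paper we leave the length of that curve uncontrolled and estimate only the motion of the plane. We prove that the plane converges
\begin{itemize}
\item for $p=1$, if the varifold is merely stationary;
\item for $p=2$, if its density is at least one;
\item for every $p<3$, if it is integral;
\item for every $p<3+\gamma$, with $\gamma>0$, if it is an area minimizing current.
\end{itemize}
The first statement holds for all regular cones with any multiplicity. It fails for every $p>1$, even for calibrated normal currents, so the other three depend in an essential way on the lower bound for the multiplicity. The precise results are Theorems~\ref{t:regular}, \ref{t:flat} and~\ref{t:example}. We also obtain an estimate which assumes no decay: a stationary integral varifold whose excess stays below $\eps$ needs at least $c\,\eps^{-3}$ dyadic scales to turn by a definite angle (Corollary~\ref{c:turning}).

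We do not settle the uniqueness problem. The hypothesis on the rate cannot be removed by our argument, and we do not know that it always holds. Nor do we exclude that one tangent cone is flat while another one is not.

The proof starts from the fact that the velocity of the rescalings is orthogonal to all infinitesimal rotations. The optimal plane can therefore turn only as a side effect of changes of shape, like a body with zero angular momentum (cf.~\cite{Mon}), and this effect is of third order. The identity itself is the classical balancing formula, used for instance in \cite{KKS} to control the ends of constant mean curvature surfaces. The remaining factor is the drop of the density ratio, which we bound through the expansions of \cite{DS2} and Almgren's strong approximation \cite{DS3}. Proposition~\ref{p:integral} is a known consequence of Almgren's approximation of varifolds (cf.~\cite{Men}); we include a short proof in the spirit of Allard's strong constancy lemma \cite{All86}. Stationary varifolds which are not integral were already known to have nonunique tangent cones \cite{HM,Kol}. The example of Section~\ref{s:example} is a quantitative variant of Kiselman's construction for plurisubharmonic functions \cite{Kis} (see also \cite{BDM}).

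\section{Excess and uniqueness}

We denote by $B_r$ the ball of radius $r$ centered at the origin of $\R^{m+n}$ and set $A_r:=B_r\setminus B_{r/2}$. If $V$ is an $m$-varifold, $\mu$ is its weight and $V_r$ is its image under $x\mapsto x/r$. Integrals with respect to $V$ are taken over pairs $(x,S)$, where $S$ is an $m$-plane. We write $P_S$ and $P_S^\perp$ for the orthogonal projections onto $S$ and $S^\perp$, and $v^\perp:=P_S^\perp v$. Matrices carry the Hilbert--Schmidt norm. For the basic theory we refer to \cite{All,Sim}.

\begin{assumption}\label{a:main}
We consider the following objects.
\begin{itemize}
\item[(V)] An $m$-varifold $V$, stationary in $B_1$, such that
\[
\mu(B_1)\le\Lambda\omega_m\qquad\text{and}\qquad \Theta:=\lim_{r\downarrow0}\frac{\mu(B_r)}{\omega_mr^m}\ge1 .
\]
\item[(C)] A set $\bC$ which is either an $m$-plane or the cone over a closed, connected, smoothly embedded minimal $(m-1)$-dimensional submanifold of the unit sphere. We denote by $\cO$ the compact manifold $\{R(\bC):R\in O(m+n)\}$, endowed with an invariant metric.
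\end{itemize}
\end{assumption}

The condition $\Theta\geq 1$ is only a normalization of the condition $\Theta>0$. The \emph{excess} of $V$ is
\[
E(r,\bC'):=r^{-m-2}\int_{B_r}\dist^2(x,\bC')\,d\mu,\qquad E(r):=\min_{\bC'\in\cO}E(r,\bC').
\]
No bound on the multiplicity is imposed beyond (V). We write $|\bC'|$ for the multiplicity one varifold of $\bC'$.

\begin{theorem}[Regular cones]\label{t:regular}
Let $V$ and $\bC$ be as in Assumption~\ref{a:main}. If $\int_0^1E(r)\frac{dr}r<\infty$, then there are $\bC_0\in\cO$ and $\theta>0$ such that $V_r\to\theta|\bC_0|$ as $r\downarrow0$.
\end{theorem}

\begin{theorem}[Flat cones]\label{t:flat}
There is $\gamma=\gamma(m,n,\Lambda)\in\,]0,1]$ with the following property. Let $V$ be as in Assumption~\ref{a:main}, let $\bC$ be a plane and suppose that
\begin{equation}\label{e:Lp}
\int_0^1E(r)^p\,\frac{dr}{r}<\infty .
\end{equation}
Then $V_r$ converges, as $r\downarrow0$, to a single plane with multiplicity $\Theta$ in each of the following cases:
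\begin{itemize}
\item[(i)] $V$ is rectifiable with density at least $1$ almost everywhere, and $p=2$;
\item[(ii)] $V$ is integral and $0<p<3$;
\item[(iii)] $V$ is the varifold of an area minimizing integral current $T$ with no boundary in $B_1$, and $0<p<3+\gamma$.
\end{itemize}
In case (iii) the tangent cone is also unique as a current.
\end{theorem}

In particular, $E(r)=O(|\log r|^{-1/3})$ implies uniqueness for area minimizing currents. The next result shows that Theorem~\ref{t:regular} is optimal.

\begin{theorem}[Rotating planes]\label{t:example}
For every $\alpha<1$ there is a closed positive $(1,1)$-current in a ball of $\mathbb C^2$, smooth outside the origin, with the following properties. It minimizes the mass among normal currents, its varifold is stationary with $\Theta=1$, and its excess relative to planes is $O(|\log r|^{-\alpha})$. All the lines $\{w=e^{i\vartheta}z\}$, $\vartheta\in\R$, are tangent to it at the origin.
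\end{theorem}

In Sections~\ref{s:first}--\ref{s:proofs} the constants $c$, $C$ and $\eps_0$ depend only on $m,n,\Lambda$ and $\bC$. For $r<1/32$ we use the abbreviation
\[
e(r):=E(32r).
\]

\section{First variations}\label{s:first}

Fix a smooth nonincreasing function $\phi$ with $\phi=1$ on $]-\infty,\frac12]$ and $\phi=0$ on $[1,\infty[$. Set $\chi(s):=-s\phi'(s)$. Since $\chi$ is smooth, nonnegative and compactly supported, $|\chi'|\le C\sqrt\chi$. With $c_\phi:=\int_{\R^m}\phi(|z|)\,dz$ we define
\[
\av{f}_r:=r^{-m}\int\chi\Big(\frac{|x|}r\Big)f\,dV,\qquad
G(r):=r^{-m}\int\phi\Big(\frac{|x|}r\Big)d\mu-\Theta c_\phi,\qquad
D(r):=\av{\frac{|x^\perp|^2}{|x|^2}}_r .
\]

\begin{lemma}[Variational identities]\label{l:identities}
Let $0<r<1$. Then $G(0^+)=0$ and
\begin{equation}\label{e:monotone}
rG'(r)=D(r).
\end{equation}
For every skew-symmetric matrix $K$,
\begin{equation}\label{e:noether}
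\av{\frac{Kx\cdot x^\perp}{|x|^2}}_r=0 .
\end{equation}
For every smooth $0$-homogeneous function $f$ on $\R^{m+n}\setminus\{0\}$,
\begin{equation}\label{e:moments}
r\frac d{dr}\av f_r=-\av{\nabla f\cdot x^\perp}_r+{\rm Err}(f),
\end{equation}
where
\begin{equation}\label{e:err}
|{\rm Err}(f)|\le C\Big(r^{-m-2}\int_{A_r}f^2|x^\perp|^2\,dV\Big)^{1/2}D(r)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
The equality $G(0^+)=0$ follows from the definition of $\Theta$. Let $\psi$ be $\phi$ or $\chi$, with $f=1$ in the first case, and test the first variation with $\psi(|x|/r)f(x)\,x$. Since $\nabla f\cdot x=0$, we have $\nabla f\cdot P_Sx=-\nabla f\cdot x^\perp$. We obtain
\[
r\frac d{dr}\Big(r^{-m}\int\psi\Big(\frac{|x|}r\Big)f\,d\mu\Big)
=-r^{-m}\int\Big(\psi\Big(\frac{|x|}r\Big)\nabla f\cdot x^\perp+\psi'\Big(\frac{|x|}r\Big)\frac{f|x^\perp|^2}{r|x|}\Big)dV .
\]
For $\psi=\phi$ this is \eqref{e:monotone}. For $\psi=\chi$ it is \eqref{e:moments}, and \eqref{e:err} follows from $|\chi'|\le C\sqrt\chi$ and the Cauchy--Schwarz inequality.

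Finally, $\dv_S(Kx)=0$ and $Kx\cdot x=0$. Hence
\[
\dv_S\big(\phi(|x|/r)Kx\big)=\chi(|x|/r)\,\frac{Kx\cdot x^\perp}{|x|^2},
\]
which gives \eqref{e:noether}.
\end{proof}

In particular $G$ is smooth, nonnegative and nondecreasing.

\section{Rotation of the optimal cone}

Given $\bC'\in\cO$, set $d(x):=\dist(x,\bC')$. We introduce a regularized distance $\rho_{\bC'}$ and a field of projections $P(x)$.
\begin{itemize}
\item If $\bC$ is a plane, $\rho_{\bC'}:=d^2/|x|^2$ and $P(x)$ is the projection onto $\bC'$.
\item Otherwise fix $\delta>0$ so small that the nearest point projection onto $\bC'$ is smooth on $\{d<3\delta|x|\}$. Set $\rho_{\bC'}:=\beta(d^2/|x|^2)$, where $\beta$ is smooth and nondecreasing, $\beta(s)=s$ for $s\le\delta^2$, and $\beta$ is constant for $s\ge4\delta^2$. On $\{d<\delta|x|\}$, $P(x)$ is the projection onto the tangent plane to $\bC'$ at the point nearest to $x$. Elsewhere $P(x):=0$.
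\end{itemize}
In both cases $\rho_{\bC'}(x)$ is smooth in $(\bC',x)$ for $x\ne0$, $0$-homogeneous in $x$ and comparable to $d^2/|x|^2$. We define
\[
\tau(x,S):=|P_S^\perp P(x)|,\qquad \Psi(r,\bC'):=\av{\rho_{\bC'}}_r .
\]
Since $|x-P(x)x|\le Cd(x)$, we have
\begin{equation}\label{e:xperp}
|x^\perp|\le\tau|x|+Cd .
\end{equation}

\begin{proposition}[The optimal cone]\label{p:optimal}
There is $\eps_0>0$ such that the following holds whenever $e(r)\le\eps_0$. The function $\Psi(r,\cdot)$ has a unique minimum point $\bC_r\in\cO$, at which its Hessian is at least $c>0$. The cone $\bC_r$ depends smoothly on $r$, and
\begin{equation}\label{e:almost}
E(32r,\bC_r)\le Ce(r).
\end{equation}
\end{proposition}

When $\bC$ is a plane we write $\pi_r$ for $\bC_r$. It is the span of the $m$ principal axes of the tensor $\av{x\otimes x/|x|^2}_r$ with the largest eigenvalues.

\begin{theorem}[Speed of rotation]\label{t:speed}
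If $e(r)\le\eps_0$, then
\begin{equation}\label{e:speed1}
\Big|r\frac d{dr}\bC_r\Big|\le Ce(r)^{1/2}D(r)^{1/2}.
\end{equation}
If moreover $\bC$ is a plane and $V$ is rectifiable with density at least $1$, then
\begin{equation}\label{e:speed2}
\Big|r\frac d{dr}\pi_r\Big|\le Ce(r)\,D(r)^{1/2}.
\end{equation}
\end{theorem}

\subsection{Proof of Proposition~\ref{p:optimal}}
Consider a sequence of varifolds $V^k$ as in (V) and radii $r_k$ whose excesses $e(r_k)$ tend to $0$. Let $\bC^k$ realize $e(r_k)$. Up to subsequences, $\bC^k\to\bC^\infty$ and $V^k_{r_k}$ converges in $B_{32}$ to a stationary varifold supported in $\bC^\infty$. The mass ratios of the limit at the origin lie between $1$ and $\Lambda$. In particular it gives no mass to the origin, and by the constancy theorem \cite[Theorem 41.1]{Sim} it equals $\theta|\bC^\infty|$ with $c\le\theta\le C$. Therefore the functions $\Psi(r_k,\cdot)$ converge smoothly on $\cO$ to
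\[
\Psi_\infty(\bC')=\theta\int_{\bC^\infty}\chi(|x|)\rho_{\bC'}(x)\,d\mathcal H^m .
\]

This function vanishes only at $\bC^\infty$. Its second derivative along $s\mapsto \exp(sK)\bC^\infty$ at $s=0$ is
\[
2\theta\int_{\bC^\infty}\chi(|x|)\frac{|(Kx)^\perp|^2}{|x|^2}\,d\mathcal H^m .
\]
The integral vanishes only if $Kx$ is tangent to $\bC^\infty$, that is, if the curve is constant. So the minimum is nondegenerate.

It follows that, for $\eps_0$ small enough, $\Psi(r,\cdot)$ has a unique minimum point $\bC_r$, with Hessian at least $c$, and
\[
\Psi(r,\bC')-\Psi(r,\bC_r)\ge c\dist_\cO(\bC',\bC_r)^2\qquad\text{for all }\bC'\in\cO .
\]
Smoothness in $r$ follows from the implicit function theorem. If $\bC'$ realizes $e(r)$, then $\Psi(r,\bC')\le Ce(r)$, and hence $\dist_\cO(\bC',\bC_r)^2\le Ce(r)$. This implies \eqref{e:almost}. \qed

\subsection{Proof of Theorem~\ref{t:speed}}
Fix $r$ and let $d$, $\rho$, $P$ and $\tau$ refer to $\bC_r$. The derivative of $\Psi(s,\cdot)$ at $\bC_r$ in the direction generated by a skew-symmetric matrix $K$ is $-\av{f_K}_s$, where
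\[
f_K(x):=Kx\cdot\nabla\rho(x).
\]
We differentiate the condition that $\bC_r$ is a critical point and use the lower bound on the Hessian. This gives
\begin{equation}\label{e:implicit}
\Big|r\frac d{dr}\bC_r\Big|\le C\max_{|K|\le1}\Big|s\frac d{ds}\av{f_K}_s\Big|_{s=r}\Big| .
\end{equation}

\medskip
\noindent\emph{Step 1. The general case.} On $\bC_r$ we have $\nabla\rho=0$ and $D^2\rho=2(I-P)/|x|^2$. By smoothness and homogeneity,
\[
|f_K|\le\frac{Cd}{|x|},\qquad\Big|\nabla f_K-\frac{2(I-P)Kx}{|x|^2}\Big|\le\frac{Cd}{|x|^2}.
\]
Since $|PKx\cdot x^\perp|\le\tau|x||x^\perp|$, we conclude that
\[
\Big|\nabla f_K\cdot x^\perp-\frac{2Kx\cdot x^\perp}{|x|^2}\Big|\le C\Big(\tau+\frac d{|x|}\Big)\frac{|x^\perp|}{|x|}.
\]
The leading term has zero average by \eqref{e:noether}. Thus \eqref{e:moments} and \eqref{e:err} bound the right hand side of \eqref{e:implicit} by
\[
C\Big(r^{-m}\int_{A_r}\Big(\tau^2+\frac{d^2}{r^2}\Big)dV\Big)^{1/2}D(r)^{1/2}.
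\]
Now \eqref{e:speed1} follows from Lemma~\ref{l:tilt} and \eqref{e:almost}.

\medskip
\noindent\emph{Step 2. Planes.} Write $y:=x-Px$, so that $d=|y|$. In \eqref{e:implicit} it suffices to consider the matrices
\[
Kx=(b\cdot x)a-(a\cdot x)b,\qquad a\in\pi_r^\perp,\quad b\in\pi_r,\quad|a|=|b|=1 .
\]
For these $f_K=2f$, where $f=(a\cdot x)(b\cdot x)/|x|^2$. We have the exact formula
\[
\nabla f\cdot x^\perp=\frac{Kx\cdot x^\perp}{|x|^2}+\frac{2(a\cdot x)(b\cdot x^\perp)}{|x|^2}-\frac{2f|x^\perp|^2}{|x|^2}.
\]
The first term again has zero average. For the others we use \eqref{e:xperp} and
\[
|a\cdot x|\le|y|,\qquad|b\cdot x^\perp|\le\tau|x^\perp|,\qquad|f|\le|y|/|x| .
\]
Together with \eqref{e:moments} and \eqref{e:err}, these give
\[
\Big|r\frac d{dr}\pi_r\Big|\le C\Big(r^{-m}\int_{A_r}\frac{|y|^2}{r^2}\Big(\tau^2+\frac{|y|^2}{r^2}\Big)dV\Big)^{1/2}D(r)^{1/2}.
\]
By Lemma~\ref{l:tilt} and \eqref{e:almost}, $|y|^2\le Cr^2e(r)$ on $\spt\mu\cap B_r$, and the integral in parentheses is at most $Ce(r)^2$. This proves \eqref{e:speed2}. \qed

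\section{Taylor expansion of the mass}

In this section $\bC$ is a plane and $V$ is integral. We set $H(r):=\Psi(r,\pi_r)\ge0$.

\begin{proposition}[Expansion to order zero]\label{p:integral}
If $e(r)\le\eps_0$ and $\eps_0$ is small enough, there is an integer $Q(r)$ such that
\begin{equation}\label{e:order0}
\big|G(r)-(Q(r)-\Theta)c_\phi\big|\le Ce(r).
\end{equation}
In particular, if $E(r)\to0$, then $\Theta$ is an integer and $G(r)\le Ce(r)$ for small $r$.
\end{proposition}

\begin{proposition}[Expansion to second order]\label{p:minimizing}
There is $\gamma=\gamma(m,n,\Lambda)\in\,]0,1]$ with the following property. If $V$ is the varifold of an area minimizing integral current $T$ with no boundary in $B_1$, and if $E(r)\to0$, then for small $r$
\begin{equation}\label{e:order2}
\Big|G(r)-\frac14\,rH'(r)\Big|\le Ce(r)^{1+\gamma}.
\end{equation}
\end{proposition}

Combining Proposition~\ref{p:integral} with Theorem~\ref{t:speed} we get the following estimate, in which the excess need not decay.

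\begin{corollary}[Turning time]\label{c:turning}
If $e\le\eps\le\eps_0$ on an interval $[r,R]$, then
\[
|\pi_r-\pi_R|\le C\eps^{3/2}\big(\log(R/r)\big)^{1/2}.
\]
\end{corollary}

\begin{proof}
For $\eps_0$ small, \eqref{e:order0} and the continuity of $G$ force $Q(\cdot)$ to be constant on $[r,R]$. Hence $\int_r^RD(s)\frac{ds}s=G(R)-G(r)\le C\eps$. It remains to integrate \eqref{e:speed2} and to apply the Cauchy--Schwarz inequality.
\end{proof}

In the two proofs below we rescale so that $r=1$ and write $e$ for $e(r)$. We use coordinates $x=(z,y)\in\pi_r\times\pi_r^\perp$ and denote by $B^m_s$ and $B^n_s$ the balls of the two factors. By Lemma~\ref{l:tilt} and \eqref{e:almost},
\begin{equation}\label{e:flat}
\sup_{\spt\mu\cap B_{16}}|y|^2+\int_{B_{16}}\tau^2\,dV\le Ce .
\end{equation}
We restrict $V$ to $B^m_8\times B^n_1$, keeping the notation $V$ and $\mu$. Let $J$ be the Jacobian of $P$ on the plane $S$. Since $\tau^2$ is the sum of the squared sines of the principal angles between $S$ and $\pi_r$,
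\begin{equation}\label{e:jacobian}
1-J=\tfrac12\tau^2+O(\tau^4).
\end{equation}
By the area formula $P_\sharp(J\mu)=N(z)\,dz$, where the function $N$ takes integer values.

\subsection{Proof of Proposition~\ref{p:integral}}
Let $X\in C^\infty_c(B_8^m,\pi_r)$. By \eqref{e:flat}, $X(z)$ is an admissible test field, and $\dv_SX=\dv X+O(\tau^2|DX|)$. Using \eqref{e:jacobian} we find
\[
\Big|\int N\dv X\,dz\Big|\le Ce\,\|DX\|_\infty .
\]
Thus $\nabla N=\dv M$ in $B_8^m$ for a matrix valued measure $M$ with total variation at most $Ce$.

Fix a radial $\zeta_0\in C_c^\infty(B^m_1)$ with integral $1$ and set $\kappa:=\int N\zeta_0$. For every $\zeta\in C_c^\infty(B^m_8)$, the function $\zeta-(\int\zeta)\zeta_0$ is the divergence of a smooth field compactly supported in $B_8^m$. Therefore
\begin{equation}\label{e:weak}
\int N\zeta=\kappa\int\zeta+O(e),
\end{equation}
with a constant depending on $\zeta$. The constant is uniform over the translates of $\zeta_0$ by points of $B^m_1$.

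We claim that $\kappa$ is within $Ce$ of an integer. Extend $M$ by zero and let $w:=\Delta^{-1}\dv\dv M$, a combination of second order Riesz transforms of the entries of $M$. Then $N-w$ is harmonic in $B_8^m$. For $\bar z\in B_1^m$ we have $|\int w\,\zeta_0(\cdot-\bar z)|\le Ce$. The mean value property and \eqref{e:weak} thus give
\[
|N-w-\kappa|\le Ce\qquad\text{on }B_1^m .
\]
In particular $w$ is a summable function on $B_1^m$. The weak $(1,1)$ estimate for the Riesz transforms, applied to mollifications of $M$, yields $|\{|w|>\lambda\}\cap B_1^m|\le Ce/\lambda$. Hence $|N-\kappa|\le Ce$ on a set of positive measure, and the claim follows.

So \eqref{e:weak} holds with an integer $Q=Q(r)$ in place of $\kappa$. Since $\phi(|x|)=\phi(|z|)+O(|y|^2)$, we conclude from \eqref{e:flat} and \eqref{e:jacobian} that
\[
\int\phi(|x|)\,d\mu=\int\phi(|z|)N\,dz+O(e)=Qc_\phi+O(e).
\]
This is \eqref{e:order0}. The last assertion follows because $G(0^+)=0$. \qed

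\subsection{Proof of Proposition~\ref{p:minimizing}}
We use Almgren's strong approximation in the form of \cite[Theorem 2.4]{DS3}. It provides positive constants $\eps_1$, $\gamma$ and $C$, depending on $m,n,Q$, with the following property. Let $T$ be area minimizing and without boundary in $B_4^m\times\R^n$, and assume that
\[
P_\sharp T=Q\llbracket B_4^m\rrbracket,\qquad \mathbf E:=\|T\|(B_4^m\times\R^n)-Q|B_4^m|<\eps_1 .
\]
Then there are a closed set $F\subset B_1^m$ and a Lipschitz $Q$-valued map $u$ on $B_1^m$ such that $T$ coincides with the graph $\mathbf G_u$ on $F\times\R^n$ and
\begin{gather*}
{\rm Lip}(u)\le C\mathbf E^\gamma,\qquad|B_1^m\setminus F|\le C\mathbf E^{1+\gamma},\\
\Big|\|T\|(B_1^m\times\R^n)-Q\omega_m-\frac12\int_{B_1^m}|Du|^2\Big|\le C\mathbf E^{1+\gamma}.
\end{gather*}
Decreasing $\gamma$, we may assume that $\gamma\le1$ and that it works for all $Q\le\Lambda$.

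\medskip
\noindent\emph{Step 1. Approximation.} For small $r$ we have $Q(r)=\Theta=:Q$. Rescalings of $T$ subconverge as currents and without loss of mass \cite[Theorem 34.5]{Sim}, so every limit is an oriented plane with multiplicity $Q$. By the constancy theorem we can therefore orient $\pi_r$ so that the restriction of $T$ to $B_8^m\times B_1^n$ projects to $Q\llbracket B_8^m\rrbracket$. In particular $N\ge Q$ almost everywhere.

Apply \eqref{e:weak}, with $Q$ in place of $\kappa$, to a nonnegative $\zeta$ equal to $1$ on $B_4^m$. We get $\int_{B_4^m}(N-Q)\le Ce$. By \eqref{e:flat} and \eqref{e:jacobian}, $\mathbf E\le Ce$, and the approximation theorem applies. In particular $\int|Du|^2\le Ce$.

The area formula for $Q$-graphs and its Taylor expansion \cite{DS2} give
\[
\|\mathbf G_u\|(F\times\R^n)\ge Q|F|+\frac12\int_F|Du|^2-C\int_F|Du|^4 .
\]
Subtracting this from the expansion of $\|T\|(B_1^m\times\R^n)$, we obtain
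\[
\mu\big((B_1^m\setminus F)\times\R^n\big)\le Ce^{1+\gamma}.
\]
Over $F$ we have $N=Q$ and $\tau\le Ce^\gamma$ almost everywhere. Hence
\begin{equation}\label{e:remainder}
\int_{B_1^m}|N-Q|\,dz+\int_{B_1^m\times\R^n}\tau^4\,dV\le Ce^{1+\gamma}.
\end{equation}

\medskip
\noindent\emph{Step 2. Expansion.} Set $I:=\int\phi(|x|)\tau^2\,dV$ and recall that $H=\av{|y|^2/|x|^2}_1$. By \eqref{e:flat}, \eqref{e:jacobian} and \eqref{e:remainder},
\[
\int\phi(|z|)\,d\mu-Qc_\phi=\int\phi(|z|)(1-J)\,dV+\int\phi(|z|)(N-Q)\,dz=\frac I2+O(e^{1+\gamma}).
\]
Moreover
\[
\phi(|x|)=\phi(|z|)-\chi(|x|)\frac{|y|^2}{2|x|^2}+O(|y|^4).
\]
Therefore
\begin{equation}\label{e:GIH}
G=\tfrac12(I-H)+O(e^{1+\gamma}).
\end{equation}

Next we test the first variation with $\phi(|x|)y$. Since $\dv_Sy=\tau^2$ and $y\cdot P_Sx=|y|^2-y\cdot x^\perp$, we find
\[
I-H=-\av{\frac{y\cdot x^\perp}{|x|^2}}_1 .
\]
The plane $\pi_r$ is a critical point of $\Psi(r,\cdot)$, so $H'$ can be computed keeping it fixed. We apply \eqref{e:moments} to $f=|y|^2/|x|^2$, for which
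\[
\nabla f\cdot x^\perp=\frac{2y\cdot x^\perp}{|x|^2}-\frac{2f|x^\perp|^2}{|x|^2}.
\]
By \eqref{e:xperp} and \eqref{e:flat}, $f\le Ce$ on $\spt\mu\cap A_1$ and $\int_{A_1}|x^\perp|^2dV\le Ce$. Hence $H'=2(I-H)+O(e^2)$. Together with \eqref{e:GIH}, this proves \eqref{e:order2}. \qed

\section{Uniqueness of the tangent cone}\label{s:proofs}

We now prove Theorems~\ref{t:regular} and~\ref{t:flat}. Since $E(r/2)\le2^{m+2}E(s)$ for $s\in[r/2,r]$, the integrability of a positive power of $E$ implies $E(r)\to0$. We use the variable $t=-\log r$, denote by a dot the derivative in $t$, and integrate over a half line $[t_0,\infty[$ on which the previous results apply. By \eqref{e:monotone},
\[
D=-\dot G,\qquad\int D\,dt=G(t_0)<\infty .
\]

It suffices to show that $\int|\dot\bC_r|\,dt<\infty$. Indeed, $\bC_r$ then converges to some $\bC_0$, and by \eqref{e:almost} every tangent varifold is supported in $\bC_0$. The constancy theorem shows that it equals $\theta|\bC_0|$, where $\theta$ is determined by $\Theta$. In case (iii) of Theorem~\ref{t:flat}, the tangent currents form a connected subset of $\{\pm\Theta\llbracket\bC_0\rrbracket\}$, so there is only one.

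\subsection{Proof of Theorem~\ref{t:regular} and of Theorem~\ref{t:flat}(i)}
By \eqref{e:speed1},
\[
\int|\dot\bC_r|\,dt\le C\Big(\int e\,dt\Big)^{1/2}G(t_0)^{1/2}<\infty .
\]
In case (i), \eqref{e:speed2} gives the same bound with $e^2$ in place of $e$. \qed

\subsection{Proof of Theorem~\ref{t:flat}(ii)}
If $G$ vanishes at some time, then $D$ vanishes from that time on and $\pi_r$ is eventually constant. We may thus assume $G>0$. For $0<\eta<1$, \eqref{e:speed2} and the Cauchy--Schwarz inequality give
\begin{align}
\int|\dot\pi_r|\,dt&\le C\Big(\int-\dot G\,G^{\eta-1}dt\Big)^{1/2}\Big(\int e^2G^{1-\eta}dt\Big)^{1/2}\notag\\
&\le C\Big(\frac{G(t_0)^\eta}\eta\Big)^{1/2}\Big(\int e^2G^{1-\eta}dt\Big)^{1/2}.\label{e:weighted}
\end{align}
Since $e$ is bounded, we can increase $p$ in \eqref{e:Lp} and assume $2<p<3$. Choose $\eta=3-p$. By Proposition~\ref{p:integral}, $e^2G^{1-\eta}\le Ce^p$, so the right hand side of \eqref{e:weighted} is finite. \qed

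\subsection{Proof of Theorem~\ref{t:flat}(iii)}
As before we assume $G>0$, and now $3<p<3+\gamma$. Set $q:=p/(1+\gamma)>1$. Proposition~\ref{p:minimizing} gives
\[
G\le-\tfrac14\dot H+Ce^{1+\gamma}.
\]
We multiply by $G^{q-1}$ and integrate over $[t_0,t_1]$. Since $H\ge0$ and $G$ is nonincreasing in $t$, an integration by parts shows that
\[
-\int_{t_0}^{t_1}\dot H\,G^{q-1}dt\le H(t_0)G(t_0)^{q-1}.
\]
By H\"older's inequality,
\[
\int_{t_0}^{t_1}G^q\,dt\le\tfrac14H(t_0)G(t_0)^{q-1}+C\Big(\int e^p\,dt\Big)^{1/q}\Big(\int_{t_0}^{t_1}G^q\,dt\Big)^{1-1/q}.
\]
Letting $t_1\to\infty$ we conclude that $\int G^q\,dt<\infty$.

Define $\eta$ by $(1-\eta)(1+\gamma)=p-2$. Then $0<\eta<1$, because $2<p<3+\gamma$, and $(1-\eta)p/(p-2)=q$. Hence
\[
\int e^2G^{1-\eta}dt\le\Big(\int e^p\,dt\Big)^{2/p}\Big(\int G^q\,dt\Big)^{(p-2)/p}<\infty ,
\]
and \eqref{e:weighted} completes the proof. \qed

\section{Rotating planes}\label{s:example}

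In this section we prove Theorem~\ref{t:example}. It is enough to obtain, for every $\alpha\in\,]0,1[$, the bound $E(r)=O(|\log r|^{-\alpha}\log|\log r|)$. Write $x=(z,w)\in\mathbb C^2$. For large $s$, and for a constant $k$ to be chosen, set
\begin{gather*}
a(s):=e^{i\log s},\qquad h(s):=s^{-\alpha/2},\qquad g(s):=ks^{\alpha-1},\\
q(x,s):=\frac{|w-a(s)z|^2}{|x|^2}+h(s)^2,\qquad\psi:=\tfrac12\log q,\qquad
U(x,s):=(1+g)\psi-s-\frac k\alpha s^\alpha .
\end{gather*}
We define $u(x):=U(x,t(x))$, where $t(x):=-\log|x|$.

\medskip
\noindent\emph{Step 1. The function $u$ is plurisubharmonic near $0$.} For $\xi\in\mathbb C^2$ let
\[
\omega:=\frac{|x\wedge\xi|}{|x|^2},\qquad\sigma:=\partial t(\xi),
\]
and denote by $L$ the Levi form in $x$, evaluated on $\xi$. The Hermitian form $|x|^2q$ has determinant $h^2(2+h^2)$. Consequently
\[
Lt=-\frac{\omega^2}2,\qquad L\psi=\Big(\frac{h^2(2+h^2)}{q^2}-1\Big)\frac{\omega^2}2 .
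\]
Since $U_s=g'\psi+(1+g)\psi_s-1-g$, the chain rule gives
\begin{equation}\label{e:levi}
Lu=\Big((1+g)\frac{h^2(2+h^2)}{q^2}-g'\psi-(1+g)\psi_s\Big)\frac{\omega^2}2+2\operatorname{Re}\big(\partial_xU_s(\xi)\bar\sigma\big)+U_{ss}|\sigma|^2 .
\end{equation}

We have $h^2\le q\le3$, $|a'|+|h'|\le C/s$ and $|a''|+|h''|\le C/s^2$. Moreover $\psi(\cdot,s)$ is constant on complex lines through the origin. Therefore, with absolute constants,
\begin{gather*}
|\psi|\le C\log s,\qquad|\psi_s|\le\frac C{s\sqrt q},\qquad|\psi_{ss}|\le\frac C{s^2q}\le Cs^{\alpha-2},\\
|\partial_x\psi(\xi)|\le\frac{C\omega}{\sqrt q},\qquad|\partial_x\psi_s(\xi)|\le\frac{C\omega}{sq}.
\end{gather*}
Let $s$ be large, depending on $k$ and $\alpha$. Then $g\le1$ and $|g'|\le1/s$. The terms $g'\psi$ and $\psi_s$ are $o(h^2/q^2)$, so the large parenthesis in \eqref{e:levi} lies between $h^2/q^2$ and $Ch^2/q^2$. The mixed term is bounded by
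\[
\frac{C\omega|\sigma|}{sq}\le\frac{h^2\omega^2}{4q^2}+Cs^{\alpha-2}|\sigma|^2 .
\]
Finally,
\[
U_{ss}=-g'+g''\psi+2g'\psi_s+(1+g)\psi_{ss}\ge\big(k(1-\alpha)-C\big)s^{\alpha-2}.
\]
The constants $C$ do not depend on $k$. Choosing $k$ large, we conclude that $Lu\ge0$ in a punctured ball. Since $s^{\alpha-2}\le h^2$, the same estimates show that, with $q$ and $h$ evaluated at $s=t(x)$ and $C$ now depending on $k$,
\begin{equation}\label{e:laplacian}
0\le\Delta u\le\frac{Ch^2}{|x|^2q^2}.
\end{equation}

\medskip
\noindent\emph{Step 2. The current.} As $x\to0$, $u(x)/\log|x|\to1$. Hence $u$ extends to a plurisubharmonic function across the origin, and $T:=\frac i\pi\partial\bar\partial u$ is a closed positive current with Lelong number $1$ at $0$. It is calibrated by the K\"ahler form $\Omega$, and so it minimizes the mass among normal currents.

Diagonalizing the Levi form, we write $T$ as a superposition of complex lines. This defines a varifold $V$ whose weight $\mu$ is the mass of $T$, a constant multiple of $\Delta u\,dx$. For a complex line $S$ and a vector field $X$, $\dv_SX$ is the value of $d(\iota_X\Omega)$ on $S$. Thus $\delta V(X)=T(d(\iota_X\Omega))=0$, and $V$ is stationary with $\Theta=1$.

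\medskip
\noindent\emph{Step 3. The excess.} Let $t_r:=-\log r$ and $\ell_r:=\{w=a(t_r)z\}$. For $x\in B_r$,
\[
\dist^2(x,\ell_r)\le C|x|^2\Big(q(x,t(x))+\frac{(t(x)-t_r)^2}{t_r^2}\Big).
\]
The set $\{w=az\}$ is a great circle in the unit sphere $\mathbb S^3$, hence of codimension two. Therefore
\[
\int_{\mathbb S^3}\frac{h^2}{q^2}\le C,\qquad\int_{\mathbb S^3}\frac{h^2}q\le Ch^2\log\frac1h .
\]
By \eqref{e:laplacian},
\[
E(r,\ell_r)\le C\int_{t_r}^\infty e^{-4(t-t_r)}\Big(t^{-\alpha}\log t+\frac{(t-t_r)^2}{t_r^2}\Big)dt\le Ct_r^{-\alpha}\log t_r .
\]
Given $\vartheta$, there is a sequence $r_j\downarrow0$ with $a(t_{r_j})=e^{i\vartheta}$. By the last estimate and the constancy theorem, $V_{r_j}$ converges in $B_1$ to the line $\{w=e^{i\vartheta}z\}$ with multiplicity one. The bound $E(Rr,\ell_r)\to0$ holds in the same way for each fixed $R$, so the convergence holds in all of $\mathbb C^2$. \qed

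\appendix
\section{Tilt and height estimates}

For planes the following lemma is classical (cf.~\cite{All,Sim}). We use the notation introduced before Proposition~\ref{p:optimal}, with $\delta$ small enough.

\begin{lemma}[Tilt and height]\label{l:tilt}
For every $\bC'\in\cO$ and $r<1/2$,
\[
r^{-m}\int_{A_r}\tau^2\,dV\le CE(2r,\bC').
\]
If $\bC'$ is a plane, $A_r$ can be replaced by $B_r$. If in addition $V$ is rectifiable with density at least $1$, then $d^2\le Cr^2E(2r,\bC')$ on $\spt\mu\cap B_r$.
\end{lemma}

\begin{proof}
Rescale so that $r=1$ and set $v:=|x|^2\rho_{\bC'}/2$. Consider the points with $1/4<|x|<2$ and $d<\delta|x|$. There $v=d^2/2$, $\nabla v$ lies in the kernel of $P$, and
\[
D^2v=I-P+B,\qquad B=PBP .
\]
The eigenvalues of $B$ on the image of $P$ are $-k_id/(1-k_id)$, where the $k_i$ are the principal curvatures of $\bC'$ in the direction of $\nabla v$. By minimality $\sum k_i=0$, so $|B|\le Cd$ and $|\tr B|\le Cd^2$. Hence, for $\delta$ small,
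\[
\dv_S\nabla v=\tau^2+\tr B-\tr(P_S^\perp B)\ge\tfrac12\tau^2-Cd^2,\qquad|P_S\nabla v|\le d\tau+Cd^2 .
\]
The two inequalities also hold, with larger constants, at the points of the annulus where $d\ge\delta|x|$. The first claim follows by testing the first variation with $\zeta^2\nabla v$, where $\zeta$ is a cut-off function supported in the annulus and equal to $1$ on $A_1$.

For a plane, $v$ is smooth and $B=0$ everywhere, so we can take $\zeta=1$ on $B_1$. In this case $d^2$ is convex, hence subharmonic on $V$. The last claim is then the mean value inequality \cite[Theorem 17.7]{Sim}, because the density is at least $1$ at every point of $\spt\mu$ by upper semicontinuity.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} D.~Adams and L.~Simon, Rates of asymptotic convergence near isolated singularities of geometric extrema, \emph{Indiana Univ. Math. J.} 37 (1988).

\bibitem{All} W.~K. Allard, On the first variation of a varifold, \emph{Ann. of Math.} 95 (1972).

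\bibitem{All86} W.~K. Allard, An integrality theorem and a regularity theorem for surfaces whose first variation with respect to a parametric elliptic integrand is controlled, \emph{Proc. Sympos. Pure Math.} 44 (1986).

\bibitem{AA} W.~K. Allard and F.~J. Almgren, Jr., On the radial behavior of minimal surfaces and the uniqueness of their tangent cones, \emph{Ann. of Math.} 113 (1981).

\bibitem{Alm} F.~J. Almgren, Jr., \emph{Almgren's big regularity paper}, World Scientific, 2000.

\bibitem{BDM} M.~Blel, J.-P. Demailly and M.~Mouzali, Sur l'existence du c\^one tangent \`a un courant positif ferm\'e, \emph{Ark. Mat.} 28 (1990).

\bibitem{DMS} C.~De Lellis, P.~Minter and A.~Skorobogatova, The fine structure of the singular set of area-minimizing integral currents III, arXiv:2304.11553.

\bibitem{DSk} C.~De Lellis and A.~Skorobogatova, The fine structure of the singular set of area-minimizing integral currents I: the singularity degree of flat singular points, preprint, 2023.

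\bibitem{DS2} C.~De Lellis and E.~Spadaro, Multiple valued functions and integral currents, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} 14 (2015).

\bibitem{DS3} C.~De Lellis and E.~Spadaro, Regularity of area minimizing currents I: gradient $L^p$ estimates, \emph{Geom. Funct. Anal.} 24 (2014).

\bibitem{HM} J.~E. Hutchinson and M.~Meier, A remark on the nonuniqueness of tangent cones, \emph{Proc. Amer. Math. Soc.} 97 (1986).

\bibitem{Kis} C.~O. Kiselman, Tangents of plurisubharmonic functions, in \emph{International Symposium in Memory of Hua Loo Keng}, Vol.~II, Springer, 1991.

\bibitem{Kol} J.~Kol\'a\v r, Non-unique conical and non-conical tangents to rectifiable stationary varifolds in $\R^4$, \emph{Calc. Var. Partial Differential Equations} 54 (2015).

\bibitem{KKS} N.~J. Korevaar, R.~Kusner and B.~Solomon, The structure of complete embedded surfaces with constant mean curvature, \emph{J. Differential Geom.} 30 (1989).

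\bibitem{KW} B.~Krummel and N.~Wickramasekera, Analysis of singularities of area-minimizing currents, Parts I and II, preprints, 2023; Part III, arXiv:2607.13356.

\bibitem{Men} U.~Menne, A Sobolev Poincar\'e type inequality for integral varifolds, \emph{Calc. Var. Partial Differential Equations} 38 (2010).

\bibitem{Mon} R.~Montgomery, Gauge theory of the falling cat, \emph{Fields Inst. Commun.} 1 (1993).

\bibitem{Sim83} L.~Simon, Asymptotics for a class of nonlinear evolution equations, with applications to geometric problems, \emph{Ann. of Math.} 118 (1983).

\bibitem{Sim} L.~Simon, \emph{Lectures on geometric measure theory}, Australian National University, 1983.

\bibitem{Whi} B.~White, Tangent cones to two-dimensional area-minimizing integral currents are unique, \emph{Duke Math. J.} 50 (1983).

\end{thebibliography}
\end{document}
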